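\documentclass[reqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.5cm,right=3.5cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}_{\mathrm m}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\tr}{\operatorname{tr}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
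\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{\Large\scshape Twisted configuration spaces and\\ exponential sums with prime modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the roots of a separable irreducible polynomial of any degree $d\geq 2$ are equidistributed modulo the primes of $\bF_q[t]$, for every fixed $q$ which is large in terms of $d$. We also prove that Kloosterman sums with prime modulus have mean zero, and take each sign with positive frequency, for every large fixed $q$. Both results hold in all characteristics. They follow from a vanishing theorem for the cohomology of configuration spaces of curves with non-local twisted coefficients.
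\end{abstract}

\section{Introduction}

Several classical families of exponential sums are much better understood for composite moduli than for prime ones. Examples are the Weyl sums for the roots of a polynomial congruence \cite{Hoo} and Kloosterman sums \cite{Ka80,FM}. These sums have no Euler product, because the factor which a prime $p$ contributes to the sum modulo $b$ depends on the cofactor $b/p$.

Over $\bF_q[t]$ this difficulty has a geometric meaning. A squarefree modulus is a configuration of particles in the line. The sum is the trace of Frobenius on a coefficient system which is not local: what it attaches to one particle depends on all the others. Miller and Palmer \cite{MP} showed how to compute with the simplest non-local twist, an orientation of the configuration. Our aim is to treat the twists coming from exponential sums, and so to settle two problems about prime moduli when $q$ is large and fixed.

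\paragraph{Background.}
We begin with what is known over the integers. Let $f\in\bZ[x]$ be irreducible of degree $d\geq 2$.

\begin{theorem}[\cite{Hoo}]
As $b$ runs through the positive integers and $\nu$ through the roots of $f$ modulo $b$, the fractions $\nu/b$ are equidistributed modulo $1$.
\end{theorem}

\begin{theorem}[\cite{DFI,To}]\label{tDFI}
If $d=2$, this remains true when $b$ is restricted to primes.
\end{theorem}

Theorem \ref{tDFI} is conjectured to hold in every degree, and for the whole vector $(\nu,\dotsc,\nu^{d-1})/p$. See \cite{Hr} and the appendix to \cite{KS}, which also discusses a function field analogue. As far as we know, no case with $d\geq 3$ has been proved, either over $\bZ$ or over $\bF_q[t]$ with $q$ fixed.

For the second problem, write the Kloosterman sum $\sum_x \exp(2\pi i(x+a\bar x)/p)$ as $2\sqrt p\cos\theta_p$. Katz \cite{Ka80} conjectured that for fixed $a\neq 0$ the angles $\theta_p$ follow the Sato--Tate law, and he later proved the version in which $a$ varies modulo one large prime \cite{Ka88}. For fixed $a$, we know of no proof that $\cos\theta_p$ has mean zero, or even that it changes sign infinitely often. The available results allow the modulus to be composite.

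\begin{theorem}[\cite{FM}]
For $a=1$, the Kloosterman sum takes each sign for infinitely many squarefree moduli with at most $23$ prime factors.
\end{theorem}

The number $23$ has since been lowered; see for example \cite{Xi}.

\paragraph{Polynomial congruences.}
Fix a non-trivial additive character $\psi$ of $\bF_q$. The analogue of the circle is the compact group $\mathbb T=\bF_q((1/t))/\bF_q[t]$. For $\alpha\in\mathbb T$, let $e(\alpha)$ be $\psi$ applied to the coefficient of $t^{-1}$ in $\alpha$. The letter $P$ always denotes a monic irreducible polynomial.

Let $f\in\bF_q[t][x]$ have degree $d\geq2$ in $x$, and be irreducible and separable over $\bF_q(t)$. Let $g$ be the number of its irreducible factors over $\overline{\bF}_q(t)$. Write $\cR_n$ for the set of pairs $(P,\nu)$ with $\deg P=n$ and $\nu$ a root of $f$ modulo $P$. By Weil's theorem, $|\cR_n|=gq^n/n+O(q^{n/2})$ if $g\mid n$, and $\cR_n$ is empty for all other large $n$.

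\begin{atheorem}\label{tA}
Let $q\geq(4d+9)^{480d^2}$ and let $n$ be sufficiently large in terms of $f$. For every non-zero $h=h_1x+\dotsb+h_{d-1}x^{d-1}$, with $h_i\in\bF_q[t]$ of degree at most $n$,
\[
\Bigl|\sum_{(P,\nu)\in\cR_n} e\bigl(h(\nu)/P\bigr)\Bigr|\leq n\,q^{1/2}\,q^{\,n-n/(40d)}.
\]
In particular the points $(\nu/P,\dotsc,\nu^{d-1}/P)$, for $(P,\nu)\in\cR_n$, become equidistributed in $\mathbb T^{d-1}$ as $n\to\infty$ through multiples of $g$.
\end{atheorem}

\paragraph{Kloosterman sums.}
For $a\in\bF_q[t]$ prime to $P$, put
\[
\Kl(a;P)=\sum_{x\bar x\equiv1\ (\mathrm{mod}\ P)} e\bigl((x+a\bar x)/P\bigr)=2q^{\deg P/2}\cos\theta_P .
\]
The Sato--Tate law says that each function $\sym_k(\theta)=\sin((k+1)\theta)/\sin\theta$ with $k\geq1$ has mean zero on the angles $\theta_P$.

\begin{atheorem}\label{tB}
Let $k\geq1$ and $q\geq10^{3000k}$. For every non-zero $a\in\bF_q[t]$ and every $n>\deg a$,
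\[
\Bigl|\sum_{\deg P=n}\sym_k(\theta_P)\Bigr|\leq 2^k n\,q^{1/2}\,q^{\,n-n/112}.
\]
\end{atheorem}

\begin{corollary}\label{cSigns}
Let $q\geq10^{6000}$ and $a\neq0$. As $n\to\infty$, the mean of $\cos\theta_P$ over the primes of degree $n$ tends to zero, and $\Kl(a;P)$ takes each sign for a proportion at least $\frac18-o(1)$ of these primes.
\end{corollary}

We do not prove the full Sato--Tate law for a fixed $q$, since our bound on $q$ grows with $k$. Theorem \ref{tB} gives that law only if one first lets $n\to\infty$ and then $q\to\infty$. None of our results applies to small $q$, and we have not optimized the constants.

Chai and Li \cite{CL} proved a Sato--Tate law over function fields for different sums, formed with the character $\psi\circ\mathrm{Tr}$ of the residue field. Those are the traces of a single sheaf on a curve. The direct analogue of the classical character is instead
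\begin{equation}\label{eLagrange}
e(y/P)=\psi\Bigl(\sum_{P(\vartheta)=0} y(\vartheta)/P'(\vartheta)\Bigr),
\end{equation}
by Lagrange interpolation. The factor $1/P'(\vartheta)$ is the non-local twist that we have to deal with.

\paragraph{Non-local coefficient systems.}
Let $\Bbbk$ be an algebraically closed field, $A\subseteq\bA^1$ a non-empty open set and $t\colon Z\to A$ a finite \'etale cover with $g$ connected components. For $n$ divisible by $g$, let $F_n(Z)\subseteq Z^n$ be the space of ordered configurations $(z_1,\dotsc,z_n)$ which have $n/g$ particles on each component and whose coordinates $t_i=t(z_i)$ are distinct. Given a lisse $\Ql$-sheaf $\cF$ on $Z\times\bG$, define a lisse sheaf on $F_n(Z)$ by
\[
\cF_n=\bigotimes_{i=1}^n\cF(z_i,v_i),\qquad v_i=\prod_{l\neq i}(t_i-t_l)^{-1}.
\]
Here $\cF(z_i,v_i)$ denotes the pullback of $\cF$ along the map $(z_i,v_i)$.

Call $\cF$ \emph{tame} if it is tamely ramified along $Z\times\{0\}$. Let $\zeta_1,\dotsc,\zeta_r$, with $r\geq2$, be points of one fiber of $t$, not necessarily distinct. Call this tuple \emph{non-resonant} if the sheaf
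\begin{equation}\label{eTest}
\bigotimes_{i=1}^r\cF(\zeta_i,w_i),\qquad w_i=\prod_{l\neq i}(\sigma_i-\sigma_l)^{-1},
\end{equation}
on the space $F_r(\bA^1)$ of configurations $(\sigma_1,\dotsc,\sigma_r)$ has no non-zero global section. Theorems \ref{tA} and \ref{tB} are deduced from the following.

\begin{atheorem}\label{tC}
Suppose that $\cF$ is tame and that infinitely many fibers of $t$ contain a non-resonant $r$-tuple. Then
\[
H^i(F_n(Z);\cF_n)=0\qquad\text{for}\quad i<N:=\Bigl\lfloor\frac{n}{(2r+1)\max(4,g)}\Bigr\rfloor .
\]
\end{atheorem}

\paragraph{Cutting with twisted coefficients.}
Miller and Palmer handle the non-locality of an orientation by running McDuff's argument \cite{Mc} with twisted coefficients throughout. They cut a configuration into a Euclidean part and a remainder, settle the Euclidean case, and show that particles passing between the two parts do not change homology with abelian coefficients.

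We make a similar cut near configurations which have a particle at infinity. We cut off the clusters of colliding particles, each of which is modelled on a configuration space of the affine line. The remaining particles contribute a coefficient system with abelian monodromy, which can be discarded. The theorems of \cite{MP} do not apply here, since our sheaves are wildly ramified and have no topological counterpart. The Lefschetz hyperplane theorem takes the place of stabilization and group completion.

Two ideas are borrowed. That a neighborhood of an arbitrary linear section carries the low-degree cohomology goes back to Goresky and MacPherson \cite{GM}. Choosing a special hyperplane, and splitting a sheaf near it as a tensor product, is the method of Sawin and Shusterman \cite{SS} for short sums of trace functions. Their paper also treats sums over roots of quadratic congruences, by means of binary quadratic forms.

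The closest recent results are those of Ellenberg and Shusterman \cite{ES} and of Ma \cite{Ma}. They obtain cancellation for fixed $q$ from homological vanishing for configuration spaces, in the spirit of \cite{EVW}. Their coefficient systems come from braided vector spaces and are studied by comparison with characteristic zero, which is not available here.

\paragraph{Outline.}
In \S\ref{sTools} we collect the standard results that we use. In \S\ref{sModels} we construct local models for $\cF_n$ and show that they account for its local cohomology. In \S\ref{sLine} we compute with the model of a non-resonant cluster, and in \S\ref{sCurves} we deduce Theorem \ref{tC}. Finally, in \S\ref{sPrimes} we use the sign representation to pass to primes and prove Theorems \ref{tA} and \ref{tB}.

\section{A Lefschetz criterion, a K\"unneth formula and a bound on total degree}\label{sTools}

Until \S\ref{sPrimes}, varieties are over $\Bbbk$ and may be disconnected. Sheaves are constructible $\Ql$-sheaves, with $\ell$ invertible in $\Bbbk$.

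\begin{definition}
A bounded constructible complex $Q$ has \emph{depth at least $m$} if $Q[m]$ lies in ${}^pD^{\geq0}$ for the middle perversity.
\end{definition}

A lisse sheaf on a smooth variety of pure dimension $m$ has depth at least $m$. Lower bounds for depth are preserved by restriction to open sets, and by derived direct image under quasi-finite maps \cite[2.2.5]{BBD}.

\begin{proposition}\label{pDepth}
Let $Q$ be a complex of depth at least $m$ on a variety $S$.
\begin{itemize}
\item[\textup{(i)}] The restriction of $Q$ to an effective Cartier divisor has depth at least $m-1$.
\item[\textup{(ii)}] If $S=S'\times S''$ with $S'$ affine and $S''$ projective, then $H^i_c(S;Q)=0$ for $i<m-\dim S''$.
\item[\textup{(iii)}] If $Y\subseteq S$ is closed, then $H^i(S;Q)\to H^i(S\smallsetminus Y;Q)$ is injective for $i<m-\dim Y$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) is \cite[4.1.10]{BBD}. Derived direct image under a map with fibers of dimension at most $c$ lowers depth by at most $c$ \cite[4.2.4]{BBD}. For (ii), apply this to $S\to S'$ and use Artin's vanishing theorem \cite[4.1.2]{BBD}. For (iii), the exceptional restriction of $Q$ to $Y$ has depth at least $m$. Mapping $Y$ to a point gives $H^i_Y(S;Q)=0$ for $i<m-\dim Y$.
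\end{proof}

Next we recall Milnor fibers. Let $O$ be the henselization of $\Bbbk[\lambda]$ at $\lambda=0$, let $K$ be its fraction field and let $\bar K$ be an algebraic closure of $K$.

\begin{definition}
A \emph{degeneration} $(B,U,\cL,y)$ consists of a variety $B$ with a function $\lambda\colon B\to\bA^1$, an open subset $j\colon U\hookrightarrow B$ on which $\lambda\neq0$, a lisse sheaf $\cL$ on $U$ and a closed point $y\in B$ with $\lambda(y)=0$. Its \emph{Milnor fiber} is
\[
M_y=(B_{(y)}\times_BU)\otimes_K\bar K,
\]
where $B_{(y)}$ is the henselization of $B$ at $y$.
\end{definition}

Thus $R\Gamma(M_y;\cL)$ is the stalk at $y$ of the nearby cycles of $Rj_*\cL$.

\begin{proposition}\label{pMilnor}
\begin{itemize}
\item[\textup{(i)}] If $H^i(M_y;\cL)=0$ for $i<N$, then $(R^ij_*\cL)_y=0$ for $i<N$.
\item[\textup{(ii)}] The complex $R\Gamma(M_y;\cL)$ is unchanged when the degeneration is pulled back along a map which is smooth at the chosen point.
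\item[\textup{(iii)}] For the fiber product over $\bA^1$ of finitely many degenerations, equipped with the external product of their sheaves, this complex is the tensor product of the complexes of the factors.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) follows from the Hochschild--Serre spectral sequence for $\bar K/K$, and (ii) is smooth base change. Part (iii) combines the K\"unneth formula for $Rj_*$ over a field \cite[4.2.7]{BBD} with Gabber's K\"unneth formula for nearby cycles \cite[Th\'eor\`eme 4.7]{Il}.
\end{proof}

We will not need bounds for Betti numbers, only for the number of Frobenius eigenvalues which survive cancellation. Let $\psi_s$ be the composite of $\psi$ with the trace from $\bF_{q^s}$.

\begin{proposition}\label{pBombieri}
Let $W$ be an affine variety over $\bF_q$ defined by $L_2$ equations of degree at most $D$ in $L_1$ unknowns, and let $\varphi$ be a linear form. There are complex numbers $\beta$ and integers $c_\beta$, with $\sum|c_\beta|\leq(4D+9)^{L_1+L_2}$, such that
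\[
\sum_{\mathbf x\in W(\bF_{q^s})}\psi_s(\varphi(\mathbf x))=\sum_\beta c_\beta\beta^s\qquad\text{for all }s\geq1.
\]
\end{proposition}

\begin{proof}
Bombieri \cite[Theorem 1]{Bo} proved that the $L$-function of the exponential sum of a polynomial of degree $D'$ on $\bA^L$ has at most $(4D'+5)^L$ zeros and poles. Apply this to $\varphi+\sum y_iE_i$, where the $E_i$ are the equations and the $y_i$ are new unknowns, and divide the sum by $q^{sL_2}$.
\end{proof}

\begin{lemma}\label{lCompare}
Suppose that $T_s=\sum_\alpha a_\alpha\alpha^s=\sum_\beta c_\beta\beta^s$ for all positive $s\equiv1\pmod g$, where both sums are finite and every $|\alpha|\leq R$. Then $|T_1|\leq R\sum|c_\beta|$.
\end{lemma}

\begin{proof}
Write $s=1+gm$ and group the terms by the value of $\alpha^g$ or $\beta^g$. The functions $m\mapsto\gamma^m$ for distinct $\gamma\neq0$ are linearly independent. Hence the terms with $|\beta|>R$ add up to zero for every $m\geq0$. Now take $m=0$.
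\end{proof}

\section{Models for clusters}\label{sModels}

Let $\bar Z$ be the smooth compactification of $Z$, so that $t$ extends to a finite map $\bar Z\to\bP^1$ with $t^{-1}(A)=Z$. Let $X$ be the closure of $F_n(Z)$ in $\bar Z^n$, which is a union of connected components. Write $j\colon F_n(Z)\hookrightarrow X$ for the inclusion.

Throughout this section $y\in X$ is a closed point at which some $t_i$ equals $\infty$. For $\xi\in\bP^1$, the \emph{cluster} at $\xi$ is $I_\xi=\{i\mid t_i(y)=\xi\}$, and $n_\xi$ is its size. A particle is \emph{free} if it is the only member of its cluster and lies over $A$. Let $\Xi$ be the set of points $\xi$ whose cluster contains a non-free particle. In particular $\infty\in\Xi$.

\subsection{The effect of distant particles.}
Replace $X$ by the open neighborhood $X^\circ$ of $y$ on which the following hold: particles from different clusters have different images in $\bP^1$, the free particles lie in $Z$, and $t_i\neq0$ for $i\in I_\infty$ while $t_i\neq\infty$ for $i\notin I_\infty$. For $i\in I_\infty$ put $u_i=1/t_i$, and define
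\[
\lambda=\prod_{i\in I_\infty}u_i .
\]
This makes $(X^\circ,F_n(Z)\cap X^\circ,\cF_n,y)$ into a degeneration.

Define polynomials in a variable $T$ by
\[
R_\xi(T)=\prod_{l\in I_\infty}(u_lT-1)\prod_{l\notin I_\xi\cup I_\infty}(T-t_l)\quad(\xi\neq\infty),
\qquad
1+TR_\infty(T)=\prod_{l\notin I_\infty}(1-t_lT).
\]
Let $\rho_\xi$ be the remainder of $R_\xi$ modulo $\prod_{i\in I_\xi}(T-t_i)$, or modulo $\prod_{i\in I_\infty}(T-u_i)$ when $\xi=\infty$. Its $n_\xi$ coefficients are regular functions on $X^\circ$. Directly from the definition of $v_i$,
\begin{align}
v_i&=\lambda\,\rho_\xi(t_i)^{-1}\prod_{l\in I_\xi\smallsetminus i}(t_i-t_l)^{-1} &&(i\in I_\xi,\ \xi\neq\infty),\label{eFinite}\\
v_i&=u_i^{\,n-n_\infty}\bigl(1+u_i\rho_\infty(u_i)\bigr)^{-1}\prod_{l\in I_\infty\smallsetminus i}(t_i-t_l)^{-1} &&(i\in I_\infty).\label{eInfinite}
\end{align}
The functions $\rho_\xi(t_i)$ and $1+u_i\rho_\infty(u_i)$ are units on $X^\circ$. So a cluster sees the rest of the configuration only through $\lambda$ and $\rho_\xi$. We now treat these as independent variables.

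\begin{definition}
For $\xi\in\Xi$ define
\[
B_\xi=\bA^1\times\bigl(\bar Z\smallsetminus t^{-1}(\infty)\bigr)^{I_\xi}\times\bA^{n_\xi}\quad(\xi\neq\infty),
\qquad
B_\infty=\bigl(\bar Z\smallsetminus t^{-1}(0)\bigr)^{I_\infty}\times\bA^{n_\infty}.
\]
The coordinates are $(\lambda,(z_i),\rho_\xi)$ in the first case. In the second they are $((z_i),\rho_\infty)$, and $\lambda=\prod u_i$.

Let $U_\xi\subseteq B_\xi$ be the open set where the $z_i$ lie in $Z$, the $t_i$ are distinct, and every factor in \eqref{eFinite}, respectively \eqref{eInfinite}, is finite and non-zero. On $U_\xi$ those formulas define a lisse sheaf $\cL_\xi=\bigotimes_{i\in I_\xi}\cF(z_i,v_i)$. Let $y_\xi$ be the image of $y$ under the evident map $X^\circ\to B_\xi$.
\end{definition}

Let $B$ be the fiber product of the $B_\xi$ over $\bA^1$, and let $\Theta\colon X^\circ\to B$ be the resulting map. The preimage of the fiber product of the $U_\xi$ is $F_n(Z)\cap X^\circ$, and on this set
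\begin{equation}\label{eSplit}
\cF_n=\cL_{\mathrm{free}}\otimes\Theta^*\bigl(\boxtimes_{\xi\in\Xi}\,\cL_\xi\bigr),\qquad \cL_{\mathrm{free}}=\bigotimes_{i\text{ free}}\cF(z_i,v_i).
\end{equation}

\subsection{Cutting off the clusters.}

\begin{proposition}\label{pProduct}
Suppose that $\cF$ is tame and that at least $n/2$ particles of $y$ are free. Then $R\Gamma(M_y;\cF_n)$ is a direct sum of copies of $\bigotimes_{\xi\in\Xi}R\Gamma(M_{y_\xi};\cL_\xi)$.
\end{proposition}

This follows from \eqref{eSplit}, parts (ii) and (iii) of Proposition \ref{pMilnor}, and the next two lemmas.

\begin{lemma}
If at least $n/2$ particles of $y$ are free, then $\Theta$ is smooth at $y$.
\end{lemma}

\begin{proof}
The variety $B$ is smooth. Its coordinates are the $z_i$ of the non-free particles together with the $\rho_\xi$. It therefore suffices to show that moving only the free particles produces an arbitrary first-order change in $(\rho_\xi)_{\xi\in\Xi}$.

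Let $m$ be the number of free particles, and put $b(T)=\prod_{l\text{ free}}(T-t_l)$. These $t_l$ are distinct and $t$ is \'etale on $Z$, so the first-order change $\dot b$ can be any polynomial of degree less than $m$. We have
\[
R_\xi=\epsilon_\xi\, b\quad(\xi\neq\infty),\qquad 1+TR_\infty=\epsilon_\infty\,T^mb(1/T),
\]
where the polynomials $\epsilon_\xi$ depend only on the non-free particles. At $y$ they satisfy $\epsilon_\xi(\xi)\neq0$ and $\epsilon_\infty(0)=1$. Hence
\[
\dot\rho_\xi\equiv\epsilon_\xi\,\dot b\pmod{(T-\xi)^{n_\xi}},\qquad
\dot\rho_\infty\equiv\epsilon_\infty\,T^{m-1}\dot b(1/T)\pmod{T^{n_\infty}}.
\]
Up to invertible factors, this is the restriction of $\dot b\in H^0(\bP^1,\mathcal O(m-1))$ to the divisor $\sum_{\xi\in\Xi}n_\xi[\xi]$. That divisor has degree $n-m\leq m$, so the restriction map is surjective.
\end{proof}

\begin{lemma}
If $\cF$ is tame, then $\cL_{\mathrm{free}}$ is constant on $M_y$.
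\end{lemma}

\begin{proof}
Let $i$ be free. By \eqref{eFinite}, $v_i$ is $\lambda$ times a unit. So $(z_i,v_i)$ maps $X_{(y)}$ to the henselization of $Z\times\bA^1$ at $(z_i(y),0)$. Let $v$ be the coordinate on $\bA^1$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the monodromy of $\cF$ on the part $v\neq0$ of this henselization is abelian. More precisely, $\cF$ becomes constant on the tower obtained by adjoining the roots of $v$ of all orders invertible in $\Bbbk$.

A unit on $X_{(y)}$ has a compatible system of such roots by Hensel's lemma, and $\lambda$ has one in $\bar K$. Thus $M_y$ lifts to the tower, and $\cF(z_i,v_i)$ is constant on it.
\end{proof}

\section{The affine line}\label{sLine}

Call the cluster at $\xi\in A$ \emph{non-resonant} if the tuple $(z_i(y))_{i\in I_\xi}$ is non-resonant. This does not depend on the order of the tuple. Such a cluster has at least two particles, so $\xi\in\Xi$. The input from the affine line is the following.

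\begin{lemma}\label{lLine}
If the cluster at $\xi$ is non-resonant, then $H^0(M_{y_\xi};\cL_\xi)=0$.
\end{lemma}

We first record what this gives.

\begin{proposition}\label{pStalk}
Let $\cF$ be tame. Suppose that $y\in X$ has a particle over $\infty$, at least $n/2$ free particles and at least $N$ non-resonant clusters. Then $(R^ij_*\cF_n)_y=0$ for $i<N$.
\end{proposition}

\begin{proof}
Every tensor factor in Proposition \ref{pProduct} has its cohomology in degrees $\geq0$. By Lemma \ref{lLine}, at least $N$ of them have it in degrees $\geq1$. Now apply Proposition \ref{pMilnor}(i).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lLine}]
Number the cluster $1,\dotsc,r$ and write $y_\xi=(0,(\zeta_i),\rho)$, so that $\rho(\xi)\neq0$. The map $\lambda\colon B_\xi\to\bA^1$ is smooth. Hence the henselization of $B_\xi$ at $y_\xi$ remains regular and local after base change to the integral closure of $O$ in any finite extension of $K$. It follows that $M_{y_\xi}$ is integral, and so connected. It is therefore enough to find a field-valued point of $M_{y_\xi}$ over which $\cL_\xi$ has no non-zero section. We obtain one by zooming in on the cluster.

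Let $V$ be the henselization of the Gauss valuation ring of $\bar K(\sigma_1,\dotsc,\sigma_r)$, and let $\Omega$ be its fraction field. The residue field of $V$ is $\Bbbk(\sigma_1,\dotsc,\sigma_r)$. Choose $\tau\in\bar K$ with $\tau^{r-1}=\lambda/\rho(\xi)$. It lies in the maximal ideal of $V$. By Hensel's lemma there are points $z_i\in Z(V)$ reducing to $\zeta_i$ with
\[
t(z_i)=\xi+\tau\sigma_i .
\]
The point $(\lambda,(z_i),\rho)\in B_\xi(V)$ reduces to $y_\xi$, so it factors through the henselization at $y_\xi$. Its generic point lies in $U_\xi$, and $\Omega$ contains $\bar K$. We thus obtain a map $\Spec\Omega\to M_{y_\xi}$.

At this point \eqref{eFinite} reads
\[
v_i=\frac{\rho(\xi)}{\rho(\xi+\tau\sigma_i)}\prod_{l\neq i}(\sigma_i-\sigma_l)^{-1}.
\]
This is a unit of $V$, and it reduces to the function $w_i$ of \eqref{eTest}. So the pullback of $\cL_\xi$ to $\Spec\Omega$ extends to a lisse sheaf on $\Spec V$, whose closed fiber is the generic fiber of the sheaf \eqref{eTest}.

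The absolute Galois group of $\Omega$ surjects onto that of the residue field of $V$, which in turn surjects onto $\pi_1(F_r(\bA^1))$. By non-resonance it fixes no non-zero vector.
\end{proof}

\section{Curves}\label{sCurves}

In this section we show that the low-degree cohomology of $\cF_n$ is detected on configurations to which Proposition \ref{pStalk} applies.

\begin{proof}[Proof of Theorem \ref{tC}]
We may assume that $N\geq1$. By the definition of $N$,
\begin{equation}\label{eN}
(2r+1)N\leq n/g\qquad\text{and}\qquad(2r+1)N\leq n/4 .
\end{equation}
Let $\bar Z_1,\dotsc,\bar Z_g$ be the components of $\bar Z$, and put $S=\prod_c\Sym^{n/g}\bar Z_c$. This is a smooth projective variety of dimension $n$, whose points are effective divisors on $\bar Z$. Forgetting the order gives a finite map $\pi\colon X\to S$. The complex $\cG=\pi_*Rj_*\cF_n$ has depth at least $n$, and
\[
H^i(S;\cG)=H^i(F_n(Z);\cF_n).
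\]

Choose distinct points $\xi_1,\dotsc,\xi_{2N}\in A$ and a non-resonant $r$-tuple over each of them. Choose also one point of $\bar Z$ over $\infty$. Let $E$ be the sum of all these points of $\bar Z$, counted with multiplicity. It has degree $\delta=2rN+1$, and $\delta\leq n/g$ by \eqref{eN}. Write $0=E_0<E_1<\dotsb<E_\delta=E$, adding one point at a time, and put
\[
S_a=\{D\in S\mid D\geq E_a\}.
\]

\emph{Restricting to $S_\delta$.}
Subtracting $E_a$ identifies $S_a$ with a product of symmetric powers of the $\bar Z_c$. It is smooth of dimension $n-a$, and $S_{a+1}$ is a divisor in it. By Proposition \ref{pDepth}(i), the restriction of $\cG$ to $S_a$ has depth at least $n-a$.

Suppose that $E_{a+1}-E_a$ is the point $z\in\bar Z_c$. Then $S_a\smallsetminus S_{a+1}$ is the product of a symmetric power of the affine curve $\bar Z_c\smallsetminus z$ with a projective variety of dimension at most $n-n/g$. Proposition \ref{pDepth}(ii) gives
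\[
H^i_c(S_a\smallsetminus S_{a+1};\cG)=0\qquad\text{for } i<n/g-a .
\]
For $a<\delta$ we have $n/g-a\geq n/g-2rN\geq N$. Since each $S_a$ is projective, it follows that
\begin{equation}\label{eInj1}
H^i(S;\cG)\longrightarrow H^i(S_\delta;\cG)\quad\text{is injective for }i<N.
\end{equation}

\emph{Removing the degenerate divisors.}
Let $Y_1\subseteq S_\delta$ be the set of divisors with fewer than $n/2$ free particles. It is closed, because being free is an open condition on a particle. A divisor with $m$ free particles lies over at most $m+(n-m)/2$ distinct points of $A$. The map $t$ is finite and $\bP^1\smallsetminus A$ is a finite set, so $\dim Y_1<3n/4$. By \eqref{eN},
\[
n-\delta-\dim Y_1>n/4-2rN-1\geq N-1 .
\]

Let $Y_2\subseteq S_\delta$ be the closed set of divisors $D$ such that $D-E$ meets at least $N$ of the fibers over $\xi_1,\dotsc,\xi_{2N}$. This condition fixes $N$ further particles up to finitely many choices, so $\dim Y_2\leq n-\delta-N$.

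Thus $Y=Y_1\cup Y_2$ has dimension at most $n-\delta-N$. By Proposition \ref{pDepth}(iii),
\begin{equation}\label{eInj2}
H^i(S_\delta;\cG)\longrightarrow H^i(S_\delta\smallsetminus Y;\cG)\quad\text{is injective for }i<N.
\end{equation}

\emph{Conclusion.}
Let $y\in X$ lie over a point of $S_\delta\smallsetminus Y$. It has a particle over $\infty$ and at least $n/2$ free particles. At more than $N$ of the points $\xi_a$, its cluster is exactly the chosen non-resonant tuple. By Proposition \ref{pStalk}, the cohomology sheaves of $\cG$ in degrees less than $N$ vanish on $S_\delta\smallsetminus Y$. So the target of \eqref{eInj2} is zero for $i<N$, and the theorem follows from \eqref{eInj1} and \eqref{eInj2}.
\end{proof}

\section{Prime moduli}\label{sPrimes}

Now let $Z\to A$ and $\cF$ be defined over $\bF_q$, and fix an identification $\Ql\cong\mathbb C$. Assume that $Z$ is connected, with $g$ geometric components, and that $\cF$ is pure of weight $0$. Fix a multiple $n$ of $g$. For $s\geq1$ put
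\[
T_s=\sum_{\mathfrak p}\tr\bigl(\Frob_{\mathfrak p}\,;\,\cF_{(\mathfrak p,\,1/P'(t(\mathfrak p)))}\bigr).
\]
The sum is over the closed points $\mathfrak p$ of $Z\otimes\bF_{q^s}$ of degree $n$ whose image in the line is a prime $P\in\bF_{q^s}[t]$, also of degree $n$. We will write $T_s$ as a sum of $s$th powers in two ways. The first bounds their size and the second bounds their number.

\subsection{The sign representation.}

\begin{lemma}\label{lSize}
Suppose that the dual of $\cF$ satisfies the hypotheses of Theorem \ref{tC} over $\overline{\bF}_q$, and let $N$ be as in that theorem. Then $T_s=\sum_\alpha a_\alpha\alpha^s$ for all $s\equiv1\pmod g$, where the sum is finite and every $|\alpha|\leq q^{n-N/2}$.
\end{lemma}

\begin{proof}
By Theorem \ref{tC} and Poincar\'e duality, the geometric cohomology $H^i_c(F_n(Z);\cF_n)$ vanishes for $i>2n-N$. By Deligne's theorem \cite[3.3.1]{De}, the eigenvalues of Frobenius in the remaining degrees have absolute value at most $q^{n-N/2}$.

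The symmetric group $\Sigma_n$ acts freely on $F_n(Z)$, and $\cF_n$ is equivariant. For $1\leq m\leq n$, let $C_m=F_n(Z)/(\Sigma_m\times\Sigma_{n-m})$ be the space of unordered configurations with $m$ marked particles. Let $\cF_n^{(-1)}$ be the descent of $\cF_n$ to $C_m$, twisted by the sign representation of $\Sigma_m$. This twist is the one given by orienting the marked particles. The cohomology of $\cF_n^{(-1)}$ is a direct summand of that of $\cF_n$ on $F_n(Z)$, so its eigenvalues obey the same bound.

A point of $C_m$ over $\bF_{q^s}$ is a pair $D'\leq D$ of reduced divisors of degrees $m$ and $n$. The trace of Frobenius at this point is $(-1)^m\mu(D')\,\kappa(D)$. Here $\mu$ is the M\"obius function, and $\kappa(D)$ is the trace on the untwisted sheaf. We have
\begin{equation}\label{eMangoldt}
-\sum_{D'\leq D}\mu(D')\deg D'=\begin{cases}n&\text{if $D$ is a single closed point,}\\0&\text{otherwise.}\end{cases}
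\end{equation}
If $D=\mathfrak p$ is a single closed point, then $v_i=1/P'(t_i)$ and Frobenius permutes the $n$ tensor factors cyclically. So $\kappa(D)$ is the term of $T_s$ indexed by $\mathfrak p$.

For $s\equiv1\pmod g$, Frobenius permutes the geometric components of $Z$ cyclically. Hence every $\mathfrak p$ in $T_s$ has $n/g$ particles on each component, and does occur. The trace formula now gives
\[
nT_s=\sum_{m=1}^n(-1)^{m+1}m\sum_i(-1)^i\tr\bigl(\Frob^s;H^i_c(C_m;\cF_n^{(-1)})\bigr).\qedhere
\]
\end{proof}

\subsection{Counting the eigenvalues.}
Let $b$ be a variable monic polynomial of degree $n$. Consider a system of equations over $\bF_q$, of degree at most $D\geq2$, in the coefficients of $b$ and some further unknowns $\mathbf x$. Its \emph{size} is the number of equations plus the number of further unknowns. Given a linear form $\varphi$, put $W_s(b)=\sum_{\mathbf x}\psi_s(\varphi(\mathbf x))$, where the sum is over the solutions in $\bF_{q^s}$.

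Residues modulo $b$ are represented by polynomials of degree less than $n$, and each contributes $n$ to the size. For such a residue $\omega$, the value $e(\omega/b)$ is $\psi_s$ of the coefficient of $t^{n-1}$. A congruence $H\equiv0\pmod b$ with $\deg_tH<cn$ is written as $H=Qb$, with a new unknown polynomial $Q$ of degree less than $(c-1)n$. As $Q$ is unique, this does not change the sum. It contributes $(2c-1)n$ to the size.

\begin{lemma}\label{lNumber}
If the system has size $L$, then
\[
\sum_{P\in\bF_{q^s}[t],\ \deg P=n}W_s(P)=\sum_\beta c_\beta\beta^s\quad\text{for all }s\geq1,\qquad\text{with}\quad\sum|c_\beta|\leq n(4D+9)^{L+12n}.
\]
\end{lemma}

\begin{proof}
By \eqref{eMangoldt} on the affine line, the left-hand side equals
\[
-\sum_{m=1}^n\frac mn\sum_{\substack{b=b_1b_2\text{ squarefree}\\ \deg b_1=m}}\mu(b_1)\,W_s(b),
\]
where $b_1$ and $b_2$ are monic. The polynomial $b$ is squarefree exactly when $\eta b'\equiv1\pmod b$ has a solution $\eta$, which is then unique. Ramanujan's formula gives
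\[
\mu(b_1)=\sum_{\gamma\bar\gamma\equiv1\ (\mathrm{mod}\ b_1)}e(\gamma/b_1).
\]
So for each $m$ the inner sum has the form considered in Proposition \ref{pBombieri}.

The polynomials $b,b_1,b_2$ and the equation $b=b_1b_2$ add $3n$ to the size. The residues $\eta,\gamma,\bar\gamma$ add at most $3n$, and the two congruences add at most $6n$. All the new equations are quadratic. Finally, $\sum_{m=1}^n m/n\leq n$.
\end{proof}

\subsection{Polynomial congruences.}

\begin{proof}[Proof of Theorem \ref{tA}]
Let $\Delta\in\bF_q[t]$ be the product of the leading coefficient and the discriminant of $f$. It is non-zero because $f$ is separable. Let $A=\{\Delta\neq0\}$, and let $Z$ be the curve $f(t,x)=0$ over $A$. This is a connected finite \'etale cover of degree $d$, with $g\leq d$ geometric components. Assume that $n$ exceeds $\deg\Delta$ and $\deg_tf$. We may also assume that $g\mid n$, since otherwise $\cR_n$ is empty.

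Take for $\cF$ the Artin--Schreier sheaf $\cL_\psi(h(t,x)v)$, where $v$ is the coordinate on $\bG$. It is pure of weight $0$ and lisse across $v=0$, so it and its dual are tame.

For all but finitely many $\xi\in A$, the polynomial $h(\xi,x)$ is non-constant and has degree less than $d$. It therefore takes different values at two of the $d$ points $\zeta_1,\zeta_2$ over $\xi$. For this pair and the dual of $\cF$, the sheaf \eqref{eTest} is
\[
\cL_\psi\Bigl(\frac{h(\zeta_2)-h(\zeta_1)}{\sigma_1-\sigma_2}\Bigr).
\]
It has rank one and is ramified along the diagonal, so the pair is non-resonant. Thus Lemma \ref{lSize} applies with $r=2$. Since $\max(4,g)\leq2d$, we have $N\geq n/(10d)-1$.

No prime of degree $n$ over $\bF_{q^s}$ divides $\Delta$. So the points $\mathfrak p$ in $T_s$ correspond to the pairs $(P,\nu)$ over $\bF_{q^s}$, and \eqref{eLagrange} gives $T_s=\sum_PW_s(P)$, where
\[
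W_s(b)=\sum_{\substack{f(\nu)\equiv0,\ \ h(\nu)\equiv\omega\\ (\mathrm{mod}\ b)}}e(\omega/b).
\]
This system has two residues $\nu,\omega$ and two congruences with $c=d+1$. Its degree is at most $d$ and its size is $(4d+4)n$. As $(4d+16)n\leq12dn$, Lemmas \ref{lCompare}, \ref{lSize} and \ref{lNumber} give
\[
|T_1|\leq n\,(4d+9)^{12dn}\,q^{1/2}\,q^{\,n-n/(20d)}.
\]
The hypothesis on $q$ says that $(4d+9)^{12dn}\leq q^{n/(40d)}$, which proves the estimate.

The characters of $\mathbb T^{d-1}$ are the maps $(\alpha_i)\mapsto e(\sum h_i\alpha_i)$ with $h_i\in\bF_q[t]$. Since $|\cR_n|\sim gq^n/n$, equidistribution follows from Weyl's criterion.
\end{proof}

\subsection{Kloosterman sums.}
Let $\cK$ be the Kloosterman sheaf on $\bG$, with a half Tate twist. We use the following facts from \cite[4.1.1, 7.4.1, 7.4.3, 11.1]{Ka88}, which hold in every characteristic. The sheaf $\cK$ is lisse of rank $2$ and pure of weight $0$, with trivial determinant. Its trace at $c\in\bF_{q^s}^\times$ is $-q^{-s/2}\sum_{x\neq0}\psi_s(x+c/x)$. At $0$ it is tame, with non-trivial unipotent monodromy. Its geometric monodromy group is $\SL_2$.

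Take $Z=A=\{a\neq0\}$ and $\cF=\Sym^k\cK(a(t)v^2)$. This sheaf is tame and self-dual.

\begin{lemma}\label{lTriple}
For every $\xi\in A$, the triple $(\xi,\xi,\xi)$ is non-resonant.
\end{lemma}

We first finish the proofs, and then return to the lemma.

\begin{proof}[Proof of Theorem \ref{tB}]
Lemma \ref{lSize} applies with $r=3$ and $g=1$, so $N\geq n/28-1$. Since $n>\deg a$, every prime of degree $n$ lies in $A$. Substituting $x\mapsto P'(\vartheta)x$ in \eqref{eLagrange} shows that the trace of $\cK(a(t)v^2)$ at the point indexed by $P$ is $-2\cos\theta_P$. Hence
\[
T_s=(-1)^k\sum_{P\in\bF_{q^s}[t],\ \deg P=n}\sym_k(\theta_P).
\]
Now $\sym_k(\theta)=\sum_i(-1)^i\binom{k-i}{i}(2\cos\theta)^{k-2i}$, and these coefficients have absolute sum at most $2^k$. Also $(2\cos\theta_P)^l=(q^{-nl/2})^s\,\Kl(a;P)^l$.

The sum $\Kl(a;b)$ is defined by three residues $x,\bar x,\omega$ and the two congruences $x\bar x\equiv1$ and $a\bar x\equiv\omega$. So its $l$th power comes from a quadratic system of size $9ln$. For $l\leq k$ we have $9ln+12n\leq21kn$. Lemmas \ref{lCompare}, \ref{lSize} and \ref{lNumber} therefore give
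\[
|T_1|\leq2^kn\,17^{21kn}\,q^{1/2}\,q^{\,n-n/56}.
\]
Since $17^{2352}<10^{3000}$, the hypothesis on $q$ gives $17^{21kn}\leq q^{n/112}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cSigns}]
Put $x_P=2\cos\theta_P\in[-2,2]$. There are $(1+o(1))q^n/n$ primes of degree $n$. By Theorem \ref{tB} for $k=1$ and $k=2$, the means of $x_P$ and $x_P^2$ tend to $0$ and $1$. On $[-2,2]$, the polynomial $x(x\pm2)/8$ is bounded above by the indicator function of $\{\pm x>0\}$, and its mean tends to $\frac18$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lTriple}]
The functions $w_i$ of \eqref{eTest} satisfy $w_1+w_2+w_3=0$. They define a map from $F_3(\bA^1)$ to the surface
\[
H=\{w\in\bG^3\mid w_1+w_2+w_3=0\}.
\]
Scaling the $\sigma_i$ scales $w$, while $w_1/w_2=-(\sigma_2-\sigma_3)/(\sigma_1-\sigma_3)$ is non-constant. So this map is dominant, and the image of $\pi_1(F_3(\bA^1))$ has finite index in $\pi_1(H)$.

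Let $\Gamma\subseteq\SL_2^3$ be the geometric monodromy group of $\bigoplus_i\cK(a(\xi)w_i^2)$ on $H$. The map $a(\xi)w_1^2\colon H\to\bG$ is dominant and $\SL_2$ is connected, so $\Gamma$ surjects onto the first factor. Consequently $\Gamma\cap(\SL_2\times1\times1)$ is a closed normal subgroup of that factor.

Consider the line $w_1=0$ in the plane containing $H$. At its generic point the second and third summands are lisse, while the first has non-trivial unipotent monodromy. The normal subgroup above thus contains a non-trivial unipotent element, so it is all of $\SL_2\times1\times1$.

This group is connected, so it also lies in the monodromy group over $F_3(\bA^1)$. For $k\geq1$ it fixes no non-zero vector in $\Sym^k\boxtimes\Sym^k\boxtimes\Sym^k$.
\end{proof}

\end{document}
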